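\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hilb}{Hilb}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\renewcommand\AA{\mathbb{A}}
\newcommand\cT{\mathcal{T}}
\newcommand\cL{\mathcal{L}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
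\numberwithin{lemma}{section}

\begin{document}

\title[Stable birational types over finite fields]
{Stable birational types and Chow motives of del Pezzo surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14G15 (primary), 14C25, 14E08, 14J26 (secondary)}

\begin{abstract}
We classify quartic del Pezzo surfaces over any finite field up to stable birational equivalence. There are at most five classes, and the zeta function determines the class. We also show that two smooth cubic surfaces over a finite field have isomorphic integral Chow motives exactly when they have the same zeta function. Both results rest on the integral Tate conjecture in codimension $2$ for a product of two surfaces, which we prove when each factor is a conic bundle over $\PP^1$ or a del Pezzo surface of degree at least $3$.
\end{abstract}

\maketitle

\tableofcontents

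\section{Introduction}

\subsection{Stable birational equivalence}
Let $S$ be a del Pezzo surface over a finite field $\FF_q$. The Frobenius element acts on the lattice $\Pic\bar S$ through a Weyl group, and this action determines the zeta function of $S$. Banwait, Fit\'e and Loughran \cite{BFL19} found the traces which occur for each $q$, and showed that every conjugacy class occurs when $q$ is large. This is the analogue of the existence half of Honda--Tate theory. The other half of that theory is Tate's theorem \cite{Tat66}, that abelian varieties with the same zeta function are isogenous. The present paper is concerned with its analogue: how are two surfaces with the same Frobenius class related?

They need not be birational. For a quartic del Pezzo surface of Picard rank one in odd characteristic, the configuration in $\PP^1$ of the five singular quadrics containing it is a birational invariant, by the classification of links in \cite{Isk96}. The number of birational classes is therefore unbounded as $q$ grows. Our first result says that these moduli disappear after multiplying by a projective space.

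Two Galois lattices are \emph{similar} if they become isomorphic after a permutation lattice is added to each. Put
$$\nu(S)=\inf\{n\geq 1 : \HH^1(\FF_{q^n},\Pic\bar S)\neq 0\},$$
the degree of the first extension over which $S$ has non-trivial Brauer group. For a quartic del Pezzo surface one has $\nu(S)\in\{1,2,3,4,\infty\}$.

\begin{theorem}\label{thm:dp4}
Let $q$ be a prime power and let $S,S'$ be quartic del Pezzo surfaces over $\FF_q$. The following are equivalent.
\begin{enumerate}
\item $S$ and $S'$ are stably birational over $\FF_q$.
\item $\Pic\bar S$ and $\Pic\bar S'$ are similar.
\item $\nu(S)=\nu(S')$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:dp4}
Quartic del Pezzo surfaces over $\FF_q$ with the same zeta function are stably birational.
\end{corollary}

The implication $(1)\Rightarrow(2)$ is classical. The case $\nu=\infty$ is that of rational surfaces, and is also known; see \cite{KST89} and \cite{CT19}. The new assertion is that irrational surfaces with similar lattices are stably birational, whatever their moduli.

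\subsection{Cubic surfaces}
A smooth cubic surface over $\FF_q$ which is not minimal is either rational or birational to a quartic del Pezzo surface. Thus Theorem \ref{thm:dp4} covers $20$ of the $25$ classes in \cite[Tab.~7.1]{BFL19}. For motives we can treat all $25$.

\begin{theorem}\label{thm:dp3}
Two smooth cubic surfaces over $\FF_q$ have isomorphic Chow motives with integer coefficients if and only if they have the same zeta function.
\end{theorem}

In particular, two such surfaces have isomorphic Chow groups of zero-cycles over every field containing $\FF_q$. With rational coefficients Theorem \ref{thm:dp3} is immediate; its content lies at the primes $2$ and $3$.

\subsection{An integral Tate conjecture}
Both theorems require algebraic cycles on a product of two unrelated surfaces. These are supplied by the following result, in which $\Gamma=\Gal(\bar\FF_q/\FF_q)$.

\begin{theorem}\label{thm:Tate}
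Let $X,X'$ be smooth projective geometrically rational surfaces over $\FF_q$. Assume one of the following.
\begin{enumerate}
\item Each of $X,X'$ is birational to a conic bundle or to a del Pezzo surface of degree at least $3$.
\item The Frobenius element has squarefree order on $\Pic\bar X$ and on $\Pic\bar X'$.
\end{enumerate}
Then $\CH^2(X\times X')\to\CH^2(\bar X\times\bar X')^\Gamma$ is surjective. Hence so is the cycle class map
$$\CH^2(X\times X')\otimes\ZZ_\ell\to \HH^4(X\times X',\ZZ_\ell(2))$$
for every prime $\ell\nmid q$.
\end{theorem}

Such surjectivity fails for geometrically rational varieties in general: Pirutka \cite{Pir11} has given counterexamples of dimension $5$. See \cite{CTK13} for the relation to unramified cohomology, and \cite{Tia25} for threefolds fibred in rational surfaces.

The idea of the proof is as follows. We sweep out $X$ and $X'$ by families of curves, over curves $B$ and $B'$, with certain prescribed reducible members. The generic member of each family carries a Galois invariant divisor class which does not descend, the obstruction being a Brauer class. We then find a curve in $B\times B'$ on which the two obstructions agree, by class field theory. Over this curve the difference of the two divisor classes descends to a divisor on a threefold, and its image in $X\times X'$ is the required cycle. For conic bundles, the choice of this curve is in the spirit of Salberger's method \cite{Sal88}.

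We pass from cycles to birational maps by means of universal torsors, as in \cite{BCTSS85}. The rationality of universal torsors with a rational point goes back to \cite{CTSSD87} for Ch\^atelet surfaces. For quartic del Pezzo surfaces in characteristic $0$ it is due to Tschinkel and Zhang \cite{TZ26}, as is the idea of proving it by tangential projection. We give a proof of the statement we need which is valid in every characteristic.

Two questions are left open. We do not know whether minimal cubic surfaces with the same zeta function are stably birational, nor whether Theorem \ref{thm:Tate} holds for all del Pezzo surfaces of degree $1$ and $2$.

\section{Generalities}

Throughout, $k=\FF_q$, $k_n=\FF_{q^n}$ and $\sigma\in\Gamma$ is the Frobenius element. A \emph{surface} is a smooth projective geometrically connected surface $X$ over $k$ such that $P=\Pic\bar X$ is torsion-free. Then $P$ is a lattice with non-degenerate intersection form, on which $\sigma$ has finite order. Objects attached to a second surface $X'$ carry a prime.

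\subsection{Algebraic classes}

\begin{definition}
A class $c\in(P\otimes P')^\Gamma$ is \emph{algebraic} if there is a $2$-cycle $z$ on $X\times X'$, defined over $k$, with $z\cdot(D\times D')=c\cdot(D\otimes D')$ for all $D\in P$ and $D'\in P'$.
\end{definition}

\begin{lemma}\label{lem:easy}\
\begin{enumerate}
\item If $c\in(P\otimes P')^\Gamma$ is algebraic over $k_m$, then $mc$ is algebraic over $k$.
\item If $Q\to P$ is an equivariant map from a permutation lattice, then the image of $(Q\otimes P')^\Gamma$ consists of algebraic classes.
\item If $L\in P^\Gamma$ and $L'\in P'^\Gamma$ are non-zero, then every invariant element of $P\otimes L'+L\otimes P'$ is algebraic.
\item Whether all of $(P\otimes P')^\Gamma$ is algebraic depends only on the birational classes of $X$ and $X'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), push the cycle forward. In (2), an invariant element is a sum of traces from fields $k_d$ of tensors $D\otimes D'$ with $D,D'$ fixed by $\sigma^d$. Such $D,D'$ are classes of divisors over $k_d$, since $\Br k_d=0$. For (3), suppose that $D\otimes L'+L\otimes D'$ is invariant. Then $(\sigma-1)D$ is a rational multiple of $L$. It is thus invariant, hence zero as $\sigma$ has finite order. So $D$ and $D'$ are invariant. Finally, a blow-up adds a permutation summand to $P$, so (4) follows from (2) on pulling back and pushing forward cycles.
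\end{proof}

\subsection{Torsors}\label{sec:torsors}
We refer to \cite[\S2]{CTS87} for the following facts. Let $T$ be a $k$-torus with character lattice $M$. As $\HH^1(k,T)=\HH^2(k,T)=0$, taking the type of a torsor gives an isomorphism
\begin{equation}\label{eqn:type}
\HH^1(X,T)\cong\Hom_\Gamma(M,P).
\end{equation}
The same holds after removing finitely many points from $X$. Now take $M=P$, and let $\cT$ be the \emph{universal torsor}, whose type is the identity. For a field $F\supset k$, evaluating $\cT$ at closed points and taking norms defines a homomorphism
$$\alpha:\CH_0(X_F)\to\HH^1(F,T).$$

\begin{lemma}\label{lem:generic}
Let $\lambda:P\to P'$ be induced by a $2$-cycle on $X\times X'$, and put $F=k(X')$. The generic fibre of the $T$-torsor over $X'$ of type $\lambda$ has class in $\alpha(\CH_0(X_F))$.
\end{lemma}
\begin{proof}
We may assume that the cycle is prime, with normalisation $Z$. If $Z$ does not dominate $X'$, then $\lambda$ factors through the permutation lattice generated by the geometric curves in the image of $Z$. The torsor is then generically trivial by Hilbert's Theorem 90. Otherwise $Z\to X'$ is finite and flat away from finitely many points of $X'$. The norm of $\cT|_Z$ along this map has type $\lambda$, and its generic fibre has class $\alpha(Z_F)$.
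\end{proof}

\subsection{Lattices}

\begin{lemma}\label{lem:similar}
Let $G$ be cyclic of order dividing $12$. Let $M\to M'$ be a map of $G$-lattices inducing an isomorphism on $\HH^1(U,-)$ for every subgroup $U$. Then $M$ and $M'$ are similar.
\end{lemma}
\begin{proof}
Choose a permutation lattice $Q$ and a map $Q\to M'$ which is surjective on $U$-invariants for all $U$. In the exact sequence
$$0\to N\to M\oplus Q\to M'\to0$$
we have $\HH^1(U,N)=0$ for all $U$. As $G$ is cyclic, $N$ is a direct summand of a permutation lattice \cite{EM75}. The similarity classes of such summands form the group $\bigoplus_{d\mid \#G}\mathrm{Cl}(\ZZ[\zeta_d])$ \cite{EM75,Swa10}, which is trivial here. It remains to split the sequence. The group $\Ext^1_G(M,\ZZ[G/U])=\HH^1(U,M^\vee)$ is dual to $\widehat{\HH}{}^{-1}(U,M)\cong\HH^1(U,M)$, and likewise for $M'$. Hence $\Ext^1_G(M',N)\to\Ext^1_G(M\oplus Q,N)$ is injective, and it kills the class of our extension.
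\end{proof}

\section{Cycles on products of surfaces}\label{sec:cycles}
In this section we construct the cycles needed for Theorem \ref{thm:Tate}. We fix a prime $\ell$, which may divide $q$.

\subsection{Families of curves}
Let $B$ be a smooth projective geometrically connected curve over $k$ with function field $K$. Let $B\to|L|$ be a morphism to a linear system on $X$, and $Y\subset B\times X$ the induced family of curves. Assume that its generic fibre $C$ is smooth and geometrically connected. Suppose given an integer $n$ divisible by $\ell$, and a divisor $\Delta$ and a rational function $u$ on $C_{Kk_n}$, with
$$\sigma\Delta-\Delta=\dv(u).$$
Write $u_d=u\cdot\sigma u\cdots\sigma^{d-1}u$. Then $b:=u_n$ has trivial divisor and is fixed by $\sigma$, so $b\in K^*$. We are free to replace $n$ by a multiple.

Let $x\in B$ be a closed point whose geometric fibres are reduced, with $j$ components each. Put $\varepsilon(x)=\sum_D\ord_D(u)$, where $D$ runs over the components of all geometric fibres above $x$. Summing $\ord_D(b)$ over the same $D$ gives
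\begin{equation}\label{eqn:epsilon}
j\deg(x)\,v_x(b)=n\,\varepsilon(x).
\end{equation}

\begin{definition}
An \emph{$\ell$-family} on $X$ consists of data as above, together with a finite set of closed points of $B$, called \emph{special}. For each special point $x$ we require the following.
\begin{enumerate}
\item The degree $d$ of $x$ is a power of $\ell$ (possibly $1$).
\item Each geometric fibre above $x$ is reduced, and has $\ell$ components which are permuted cyclically by $\sigma^d$.
\item $\varepsilon(x)\equiv1\bmod\ell$.
\end{enumerate}
\end{definition}

For a special geometric point $t$, let $M_t$ be the free abelian group on the components of $Y_t$. Write $f_t\in M_t$ for the sum of the components, and $|a|$ for the sum of the coefficients of $a\in M_t$. Put
$$M=\bigoplus_tM_t,\qquad V_t=M_t/\ZZ f_t,\qquad V=\bigoplus_tV_t.$$
There are equivariant maps $M\to P$ and $V\to P/\ZZ L$.

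Now take $\ell$-families on $X$ and $X'$, and let $v\in(V\otimes V')^\Gamma$. Let $t,t'$ be special geometric points of degrees $d,d'$, and put $\phi=\sigma^{\max(d,d')}$. Lift the $(t,t')$-component of $v$ to $E\in M_t\otimes M'_{t'}$. Then
\begin{equation}\label{eqn:rho}
(1-\phi)E=a\otimes f'_{t'}+f_t\otimes a'
\end{equation}
for some $a,a'$. We set $\rho_{t,t'}(v)=|a|\bmod\ell$. This is independent of the choices and additive in $v$.

\begin{lemma}\label{lem:rho}
If $d\neq d'$ then $\rho_{t,t'}(v)=0$. If all the $\rho_{t,t'}(v)$ vanish, then $v$ lifts to $(M\otimes M')^\Gamma$.
\end{lemma}
\begin{proof}
Summing the coefficients in \eqref{eqn:rho} gives $|a|+|a'|=0$. If $d<d'$, then $\phi$ acts trivially on $M_t$, and summing over the second factor gives $\ell a+|a'|f_t=0$. Thus $a\in\ZZ f_t$. Similarly $a'\in\ZZ f'_{t'}$ if $d>d'$. This proves the first claim.

If $\rho_{t,t'}(v)=0$, we may move a multiple of $f_t\otimes f'_{t'}$ between the two terms of \eqref{eqn:rho} to arrange $|a|=|a'|=0$. Then $a=(1-\phi)a_0$ for some $a_0$, since either $\phi$ is transitive on the components or $a=0$. Likewise $a'=(1-\phi)a_0'$. So $E-a_0\otimes f'_{t'}-f_t\otimes a_0'$ is a lift fixed by $\phi$. It suffices to choose such a lift for one pair $(t,t')$ in each $\Gamma$-orbit.
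\end{proof}

\subsection{The construction}

\begin{proposition}\label{prop:key}
Let $v\in(V\otimes V')^\Gamma$, and suppose that there are integers $r,r'$ with
$$\sum_{t'}\rho_{t,t'}(v)\equiv r\quad\text{for all }t,\qquad \sum_t\rho_{t,t'}(v)\equiv r'\quad\text{for all }t'.$$
Suppose that either $r=r'=0$, or all non-special fibres of both families are geometrically integral. Then any $c\in(P\otimes P')^\Gamma$ with the same image as $v$ in $(P/\ZZ L)\otimes(P'/\ZZ L')$ is algebraic.
\end{proposition}
\begin{proof}
We may assume that $n=n'$. Let $R\subset B$ be the finite set of closed points whose fibre is not geometrically integral. By \eqref{eqn:epsilon} we have, modulo $n$,
\begin{equation}\label{eqn:local}
\deg(x)\,v_x(b)\equiv
\begin{cases}0,&x\notin R,\\ n/\ell,&x\text{ special}.\end{cases}
\end{equation}

\emph{Step 1: a curve in $B\times B'$.} Let $\Pi$ be the set of pairs $(t,t')$ of special geometric points of equal degree, and let $\Sigma$ be the blow-up of $B\times B'$ in $\Pi$. Denote the exceptional curves by $e_z$, for $z\in\Pi$. By a \emph{line} we mean the strict transform of $x\times B'$ with $x\in R$, or of $B\times x'$ with $x'\in R'$. We regard it as a curve over the residue field of $x$ or $x'$, and call it special if that point is special. Let $\Lambda$ be the union of the lines.

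Choose integers $m_z\equiv\rho_z(v)$, constant on $\Gamma$-orbits, and line bundles $\mathcal A,\mathcal A'$ on $B,B'$ of degrees $r',r$. For $\mathcal H$ ample on $\Sigma$ and $N$ large, put
$$\cL=(\mathcal A\boxtimes\mathcal A')\Bigl(-\sum_z m_ze_z\Bigr)\otimes\mathcal H^{nN}.$$
By our hypotheses and Lemma \ref{lem:rho}, the degree of $\cL$ is divisible by $\ell$ on each special line and by $n$ on every other line. Fix a trivialisation of $\cL$ on the finite set $J$ of points where a line meets another line or an exceptional curve. Every ray class of large degree on a curve over a finite field contains a closed point, by the Chebotarev density theorem. Hence on each line $\cL$ has a section which agrees with the trivialisation on $J$ and whose divisor is a single closed point. These sections glue to a section on $\Lambda$. It lifts to $\Sigma$, as $\HH^1(\Sigma,\cL(-\Lambda))=0$ for large $N$.

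Let $\mathcal Z$ be the divisor of such a lift, with the components which meet no $e_z$ discarded. Then $\mathcal Z$ avoids $J$, each of its components dominates both $B$ and $B'$, and
\begin{equation}\label{eqn:mult}
\mathcal Z\cdot e_z\equiv\rho_z(v)\bmod\ell.
\end{equation}

\emph{Step 2: the obstructions agree.} Let $Z$ be the normalisation of a component of $\mathcal Z$. We claim that $\deg(w)v_w(b/b')\equiv0\bmod n$ for every closed point $w\in Z$. Let $x\in B$ and $x'\in B'$ be the images of $w$.

Suppose that $w$ lies over an exceptional curve. It does not lie over $\Lambda$, so its ramification indices over $B$ and $B'$ both equal its intersection multiplicity with that curve. Its residue degrees over $x$ and $x'$ are also equal, and the claim follows from \eqref{eqn:local}.

In the remaining case we have $\deg(w)v_w(b)\equiv0$. This is clear if $x\notin R$. If $x\in R$, then $w$ lies over the chosen closed point of the corresponding line. Its residue degree over $x$ is thus divisible by $\ell$ if $x$ is special, and by $n$ otherwise, which suffices. The same argument applies to $b'$, so the claim holds.

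The claim says that all local invariants of the cyclic algebra $(k_n/k,b/b')$ over $k(Z)$ vanish. The algebra is therefore split, and $b/b'$ is the norm of some $g\in(k(Z)\otimes k_n)^*$. Consider the threefold $W=Y\times_BZ\times_{B'}Y'$. It is flat over $Z$, with generic fibre $C\times C'$. By Hilbert's Theorem 90 there is $h\in(k(W)\otimes k_n)^*$ with
\begin{equation}\label{eqn:h}
h/\sigma h=u/(u'g).
\end{equation}
The divisor $\Delta\times C'-C\times\Delta'+\dv(h)$ on the generic fibre is then fixed by $\sigma$. Its closure $\Theta$ in $W$ is a $2$-cycle defined over $k$.

\emph{Step 3: the class of $\Theta$.} For a geometric point $w$ of $Z$, let $E_w$ be the part of the divisor of $h$ on $\bar W$ which lies in the fibre over $w$. On $\bar W$ we have
$$\Theta\sim\overline{\Delta\times C'}-\overline{C\times\Delta'}-\sum_wE_w.$$
Push this forward to $\bar X\times\bar X'$, and intersect with products of divisors. The first term is fibred over a curve by members of $|L'|$, each of which maps to a point of $X$. It therefore contributes an element of $P\otimes L'$. The second term contributes an element of $L\otimes P'$. If $w$ does not lie over $\Pi$, then one factor of the fibre $W_w$ is integral, because $\mathcal Z$ avoids $J$. So $E_w$ contributes an element of $P\otimes L'+L\otimes P'$ as well.

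For $z=(t,t')\in\Pi$, let $E_z\in M_t\otimes M'_{t'}$ be the sum of the $E_w$ with $w$ over $z$, taken over all components of $\mathcal Z$ with their multiplicities. Let $v_0\in V\otimes V'$ be the image of $\sum_zE_z$. Summing the cycles $-\Theta$ in the same way, we obtain an algebraic class $c_0$ with the same image as $v_0$ in $(P/\ZZ L)\otimes(P'/\ZZ L')$.

The vertical parts of the divisors of $u,u',g$ vanish in $V\otimes V'$, so $v_0$ is invariant by \eqref{eqn:h}. Let $d$ be the common degree of $t$ and $t'$. Iterating \eqref{eqn:h} gives $h/\sigma^dh=u_d/(u'_dg_d)$, with $g_d$ defined like $u_d$. Since the fibres over $t$ and $t'$ are reduced, taking vertical parts above $z$ yields
$$(1-\sigma^d)E_z=(\mathcal Z\cdot e_z)\,a_t\otimes f'_{t'}+f_t\otimes a',\qquad a_t=\sum_{D\subset Y_t}\ord_D(u_d)\,D,$$
for some $a'$. Here $|a_t|=\varepsilon(x)\equiv1$, where $x$ is the closed point below $t$. Hence $\rho_z(v_0)=\rho_z(v)$ by \eqref{eqn:mult}.

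By Lemma \ref{lem:rho}, the element $v-v_0$ lifts to $(M\otimes M')^\Gamma$. The image $c_1\in P\otimes P'$ of such a lift is algebraic by Lemma \ref{lem:easy}(2). Finally $c-c_0-c_1$ is algebraic by Lemma \ref{lem:easy}(3).
\end{proof}

\subsection{Existence of families}
For $d$ a power of $\ell$, put
$$\Psi_d(x)=1+x^d+\dots+x^{(\ell-1)d},$$
the cyclotomic polynomial of order $\ell d$. The local step in the next proof is a form of a result of Lichtenbaum \cite{Lic69}.

\begin{proposition}\label{prop:exist}
Let $L\in P^\Gamma$ and let $p_1,\dots,p_s\in P$ be very ample classes with $\Psi_d(\sigma)p_j=L$. After an extension of $k$ of degree prime to $\ell$, there is an $\ell$-family in $|L|$ with exactly $s$ special points, all of degree $d$, such that some geometric component above the $j$th point has class $p_j$. Any sufficiently large degree congruent to $1$ modulo $\ell d$ will do.
\end{proposition}
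\begin{proof}
The classes $p_j$ are fixed by $\sigma^{\ell d}$, so such an extension preserves the hypotheses. We may thus assume that $k$ is large. Let $U\subset|L|$ be the locus of smooth curves, and let $\mathcal P^e\to U$ be the degree $e$ Picard scheme of the universal curve. It is smooth and geometrically irreducible. It carries a Brauer class $\beta$, the obstruction to representing a point by a divisor. We normalise the sign of $\beta$ as follows. Suppose that a point is represented by $\Delta$ over a cyclic extension with generator $\phi$, and that $\phi\Delta-\Delta=\dv(u)$. Then the value of $\beta$ is the cyclic algebra given by the norm of $u$.

Fix $j$ and put $\phi=\sigma^d$. As $k$ is large, there is a smooth curve $D_0\in|p_j|$ defined over $k_{\ell d}$ but not over $k_d$. Put $D_i=\phi^iD_0$. Then $D_0+\dots+D_{\ell-1}$ is a reduced member of $|L|$ over $k_d$. Join it in a pencil to a smooth member which avoids its singular points. This gives a regular curve $\mathcal C$ over $O=k_d[[\tau]]$ with smooth generic fibre and special fibre $\sum D_i$.

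Let $O'=k_{\ell d}[[\tau]]$. The multidegree map $\Pic\mathcal C_{O'}\to\ZZ^\ell$ is surjective, and its target is an induced module for $\Gal(O'/O)$. Its kernel is the group of $O'$-points of a smooth $O$-group with connected fibres, which is cohomologically trivial by Lang's theorem and Hensel's lemma. So $\Pic\mathcal C_{O'}$ is cohomologically trivial. Since $D_0$ has trivial norm, there are a divisor $\Delta$ and a function $u$ on $\mathcal C_{O'}$ with
$$\phi\Delta-\Delta+D_0=\dv(u).$$
The norm of $u$ has valuation $1$. Thus $\Delta$ gives a point of $\mathcal P^e(k_d((\tau)))$, for some $e$, at which $\beta$ has invariant $1/\ell$.

We may change $e$ by any multiple of $\ell$, by adding a norm to $\Delta$. From the relations $\Delta\cdot D_i-\Delta\cdot D_{i-1}=D_0\cdot D_i$ we find
$$e\equiv-\sum_i i\,(D_0\cdot D_i)\bmod\ell.$$
For odd $\ell$ this is $0$, since $D_0\cdot D_i=D_0\cdot D_{-i}$. For $\ell=2$ it is $D_0\cdot D_1\equiv p_a(L)-1$, by adjunction. We may therefore take the same $e$ for all $j$.

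Choose distinct places $v_1,\dots,v_s$ of $k(\PP^1)$ of degree $d$, and a further place $v_0$ of degree $1$. For $j\geq1$, consider the $v_j$-adic points of $\mathcal P^e$ whose image in $|L|$ reduces to the $j$th curve constructed above, and at which $\beta$ has invariant $1/\ell$. They form a non-empty open set $\Omega_j$, since evaluation of a Brauer class is locally constant. Let $\Omega_0$ be the set of all $v_0$-adic points, which is non-empty by Lang's theorem as $U(k)\neq\emptyset$.

By a theorem of Moret-Bailly \cite[Thm.~1.3]{MB89}, there is a finite extension $K$ of $k(\PP^1)$ in which all the $v_j$ split completely, and a point of $\mathcal P^e(K)$ lying in $\Omega_j$ at each place above $v_j$. The curve $B$ with function field $K$ has a rational point, so is geometrically connected, and it maps to $|L|$. By Tsen's theorem our point is represented by a divisor $\Delta$ over some $Kk_n$. Declare one point $x_j$ above each of $v_1,\dots,v_s$ to be special. By \eqref{eqn:epsilon}, the invariant of $\beta$ at $x_j$ is $\deg(x_j)v_{x_j}(b)/n=\varepsilon(x_j)/\ell$. Hence $\varepsilon(x_j)\equiv1\bmod\ell$.
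\end{proof}

\begin{proposition}\label{prop:cyclotomic}
Let $d,d'$ be powers of $\ell$. Suppose that $(\sigma-1)\Psi_d(\sigma)$ kills $P$ and that $(\sigma-1)\Psi_{d'}(\sigma)$ kills $P'$. Then all of $(P\otimes P')^\Gamma$ is algebraic.
\end{proposition}
\begin{proof}
Here $\sigma$ has $\ell$-power order, so the invariant classes modulo the algebraic ones form an $\ell$-group. We may therefore localise at $\ell$, and make extensions of $k$ of degree prime to $\ell$. Consider the lattices
$$A=\ZZ[\sigma]/(\Psi_d(\sigma)),\qquad \tilde A=\ZZ[\sigma]/((\sigma-1)\Psi_d(\sigma)).$$
After localising, $P/P^\Gamma$ is free over the discrete valuation ring $A_{(\ell)}$. The operator $\Psi_d(\sigma)$ induces a map of $\FF_\ell$-vector spaces
$$P/(P^\Gamma+(\sigma-1)P)\to P^\Gamma/\ell P^\Gamma.$$
Choose a basis of the source which extends a basis of the kernel. Lift it to $P_{(\ell)}$ in such a way that the lifts of the kernel vectors are killed by $\Psi_d(\sigma)$; this can be arranged by subtracting invariant vectors. The images under $\Psi_d(\sigma)$ of the other lifts form part of a basis of $P^\Gamma_{(\ell)}$. It follows that $P_{(\ell)}$ is a direct sum of copies of $A_{(\ell)}$, $\tilde A_{(\ell)}$ and $\ZZ_{(\ell)}$.

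The trivial summands are handled by Lemma \ref{lem:easy}(2). It remains to treat the image $c$ of an element of $(N\otimes N')^\Gamma$, where $N\to P$ is equivariant with $N\in\{A,\tilde A\}$, and similarly for $N'\to P'$.

Let $p\in P$ be the image of $1\in N$, and let $H\in P^\Gamma$ be sufficiently ample. Apply Proposition \ref{prop:exist} with $p_1=p+H$, and also with $p_2=H$ when $N=A$. Let $\tilde V$ be the quotient of $M$ obtained by identifying all the $f_t$ with a single element $f$. It is an extension of $V$ by $\ZZ f$, and it maps to $P$. Let $D_j$ be the component of class $p_j$. Define $N\to\tilde V$ by $1\mapsto D_1$ if $N=\tilde A$, and by $1\mapsto D_1-D_2$ if $N=A$. The composite $N\to\tilde V\to P$ differs from the given map by one which factors through $\ZZ$. Do the same for $X'$. By Lemma \ref{lem:easy}(2), we may assume that $c$ is the image of some $\tilde v\in(\tilde V\otimes\tilde V')^\Gamma$.

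Let $v\in V\otimes V'$ be the image of $\tilde v$. We check the hypothesis of Proposition \ref{prop:key} with $r=r'=0$. By Lemma \ref{lem:rho} we may assume that $d=d'$. Fix $t$, and lift the image of $\tilde v$ in $V_t\otimes\tilde V'$ to $\sum_{t'}E_{t'}\in M_t\otimes M'$. Write $(1-\sigma^d)E_{t'}=a_{t'}\otimes f'_{t'}+f_t\otimes a'_{t'}$. Invariance of $\tilde v$ gives $(\sum_{t'}a_{t'})\otimes f'=0$ in $V_t\otimes\tilde V'$. Hence $\sum_{t'}a_{t'}\in\ZZ f_t$, and $\sum_{t'}\rho_{t,t'}(v)=0$. The other sums vanish by symmetry.
\end{proof}

\section{Cubic surfaces and conic bundles}
In this section we prove Theorems \ref{thm:Tate} and \ref{thm:dp3}.

\subsection{Conic bundles}

\begin{proposition}\label{prop:conic}
Let $X,X'$ be conic bundles over $\PP^1$, and suppose that $\sigma$ has $2$-power order on $P$ and $P'$. Then all of $(P\otimes P')^\Gamma$ is algebraic.
\end{proposition}
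\begin{proof}
By Lemma \ref{lem:easy} we may assume that both are relatively minimal and have singular fibres. Let $f\in P$ be the class of a fibre and $s$ a section over $\bar k$. A singular fibre over a point of degree $d$ has the form $D+\sigma^dD$, and $d$ is a power of $2$.

The fibres form a $2$-family, with $\Delta=s$ and with the singular fibres as the special ones. Indeed, $s$ and $\sigma^ds$ meet different components of $D+\sigma^dD$. So the relation $\dv(u_d)\cdot D=0$ shows that the orders of $u_d$ along the two components differ by $1$. Note that $V=f^\perp/\ZZ f$ and $V^\Gamma=0$.

Let $c\in(P\otimes P')^\Gamma$, viewed as an equivariant map $P\to P'$. For $D$ as above we have $c(f)=(1+\sigma^d)c(D)$. Thus $c(f)\cdot f'=2j$, where $j=c(D)\cdot f'$.

Suppose that $j$ is odd. The class $c(D)$ is fixed by $\sigma^{2d}$ and has odd degree on $f'$, so no power of $\sigma^{2d}$ exchanges the components of a singular fibre of $X'$. Hence the degree $d'$ of any such fibre divides $d$. By symmetry, all singular fibres of both surfaces have the same degree, and Proposition \ref{prop:cyclotomic} applies.

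Suppose that $j$ is even. Subtracting a multiple of $K_X\otimes K_{X'}$, we may assume that $j=0$. Then $c(f)=rf'$ for some $r\in\ZZ$, and the transpose of $c$ sends $f'$ to some $r'f$. Therefore
$$c-r\,s\otimes f'-r'f\otimes s'\in f^\perp\otimes f'^\perp.$$
So the image of $c$ in $(P/\ZZ f)\otimes(P'/\ZZ f')$ is an invariant element $v$ of the sublattice $V\otimes V'$. Choose a component of each singular geometric fibre, and write $v=\sum v_{t,t'}D_t\otimes D'_{t'}$. Invariance forces $v_{t,t'}=0$ when the degrees of $t,t'$ differ. When they agree, \eqref{eqn:rho} gives $\rho_{t,t'}(v)\equiv v_{t,t'}\bmod 2$.

Now $c(D_t)\equiv-\sum_{t'}v_{t,t'}D'_{t'}\bmod\ZZ f'$. Applying $1+\sigma^d$, where $d$ is the degree of $t$, we obtain $\sum_{t'}v_{t,t'}\equiv r\bmod2$. Similarly $\sum_tv_{t,t'}\equiv r'\bmod2$. Thus $c$ is algebraic by Proposition \ref{prop:key}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Tate}}
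Since $\bar X$ and $\bar X'$ are rational, we have
\begin{equation}\label{eqn:Kunneth}
\CH^2(\bar X\times\bar X')=\ZZ[\mathrm{pt}\times X']\oplus(P\otimes P')\oplus\ZZ[X\times\mathrm{pt}].
\end{equation}
The outer summands come from $k$, as both surfaces have rational points. So we must show that $(P\otimes P')^\Gamma$ is algebraic. By Lemma \ref{lem:easy}(1), it suffices to prove this, for each prime $\ell$, over some extension of degree prime to $\ell$. We may thus assume that $k$ is large and that $\sigma$ has $\ell$-power order.

In case (2) the order divides $\ell$, and Proposition \ref{prop:cyclotomic} applies with $d=d'=1$.

In case (1), Lemma \ref{lem:easy}(4) lets us assume that each surface is a relatively minimal conic bundle or a cubic surface. If $\ell=2$, then $\sigma$ fixes one of the $27$ lines of a cubic surface. Both surfaces are then conic bundles, and we use Proposition \ref{prop:conic}. Let $\ell$ be odd. A relatively minimal conic bundle then has no singular fibres, so $\sigma$ acts trivially on its Picard group. On a cubic surface, either $\sigma^\ell=1$, or $\ell=3$ and $\sigma$ has characteristic polynomial $(x-1)(x^6+x^3+1)$; see \cite[Tab.~7.1]{BFL19}. In all cases Proposition \ref{prop:cyclotomic} applies.

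The last assertion follows, since $\bar X\times\bar X'$ has no odd cohomology and hence $\HH^4(X\times X',\ZZ_\ell(2))=\CH^2(\bar X\times\bar X')^\Gamma\otimes\ZZ_\ell$. \qed

\subsection{Proof of Theorem \ref{thm:dp3}}
The motive determines the zeta function. Conversely, let $S,S'$ be cubic surfaces with the same zeta function. The conjugacy classes of $W(\mathbf E_6)$ are distinguished by their eigenvalues \cite[Tab.~7.1]{BFL19}, so there is an equivariant isomorphism $P\cong P'$. As $P$ is unimodular, \eqref{eqn:Kunneth} shows that it extends to a $\Gamma$-invariant isomorphism between the motives of $\bar S$ and $\bar S'$.

By Theorem \ref{thm:Tate}, this isomorphism and its inverse lift to correspondences $\gamma$ and $\delta$ over $k$. Then $\delta\gamma-1$ and $\gamma\delta-1$ vanish over $\bar k$. An endomorphism of the integral motive of a geometrically rational surface which vanishes over a field extension is nilpotent, by Gille's theorem \cite{Gil14}. Hence $\gamma$ is an isomorphism. \qed

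\section{Quartic del Pezzo surfaces}
In this section we prove Theorem \ref{thm:dp4}. Let $S$ be a quartic del Pezzo surface over $k$. We use the notation $T,\cT,\alpha$ of \S\ref{sec:torsors}, with $X=S$.

\subsection{Tangential projection}
Over $\bar k$, equations of the $16$ lines of $S$ are functions on the $8$-dimensional variety $\cT$. They define a map $\cT\to\AA^{16}$, which is generically an immersion. For general $\xi\in\cT$ we may compose it with the quotient by the tangent space at $\xi$, obtaining $\pi_\xi:\cT\to\AA^8$.

\begin{proposition}\label{prop:tangent}
For general $\xi$, the map $\pi_\xi$ is birational.
\end{proposition}
\begin{proof}
We work over $\bar k$. Let $E=\bar k^5$, and let $\Pf:\bigwedge^2E\to\bigwedge^4E\cong E^*$ be the map given by the five Pl\"ucker quadrics $\Pf_i$. It satisfies
$$\Pf(\omega+\eta)=\Pf(\omega)+\omega\wedge\eta+\Pf(\eta),$$
and the contraction of $\omega$ with $\Pf(\omega)$ vanishes identically. Let $G=\{\Pf=0\}$ be the cone over the Grassmannian.

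Write $\bar S$ as the blow-up of a quintic del Pezzo surface in a point. The universal torsor of the quintic surface is open in $G$, and its ten lines are cut out by the coordinates $\omega_{ij}$ \cite[\S3.1]{Sko01}. The three monomials of $\Pf_i$ cut out the singular fibres of its $i$th conic bundle. Let $a\in G$ lie over the point blown up; all its coordinates are non-zero. Choose a general $b\in G$ and put $\omega^\sharp=(b_{ij}\omega_{ij}/a_{ij})$. Then $\Pf_i(\omega)$ and $\Pf_i(\omega^\sharp)$ form a basis for the combinations of the three monomials which vanish at $a$. In particular $\Pf_i(\omega^\sharp)$ cuts out the $i$th conic through the point blown up. So $\cT\to\AA^{16}$ is birational onto
$$\mathcal Y=\{(x,\omega,y): x\neq0,\ \omega\in G,\ y=\Pf(\omega^\sharp)/x\},$$
where $x$ is the equation of the exceptional curve.

We first show that the map
$$\Phi:\textstyle\bigwedge^2E\to E^*\times E^*,\qquad\theta\mapsto(\Pf(\theta),\Pf(\theta^\sharp))$$
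is dominant. Take indices modulo $5$, and give weight $1$ to the coordinates $\theta_{i,i+1}$ and weight $0$ to the others. The three monomials of $\Pf_i$ have weights $2,1,0$. Hence the span of the components of $\Phi$ has a basis with leading monomials
$$\theta_{i+1,i+2}\,\theta_{i+3,i+4},\qquad\theta_{i+2,i+3}\,\theta_{i+1,i+4}\qquad(i\in\ZZ/5\ZZ).$$
The first five are the edges of a $5$-cycle on the variables of weight $1$, and each of the last five involves a new variable. They are thus algebraically independent, and so are the components of $\Phi$.

By scaling we may take $\xi=(1,\eta,\Pf(\eta^\sharp))$. Put $\theta=\omega-x\eta$, and consider the linear maps
$$n=\omega\wedge\eta,\qquad m=y-\omega^\sharp\wedge\eta^\sharp+x\Pf(\eta^\sharp).$$
Here $m\in E^*$, while $n$ lies in the $3$-dimensional annihilator of the plane $\eta$. On $\mathcal Y$ we have
\begin{equation}\label{eqn:Pf}
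\Pf(\theta)=-xn,\qquad\Pf(\theta^\sharp)=xm.
\end{equation}
So these eight independent linear forms vanish to order two at $\xi$, and $\pi_\xi=(n,m)$.

Fix non-zero values of $n$ and $m$. By \eqref{eqn:Pf}, on the fibre of $\pi_\xi$ the bivector $\theta$ lies in the vector space
$$\Lambda=\{\theta\in\textstyle\bigwedge^2\ker n:\theta^\sharp\in\bigwedge^2\ker m\},\qquad\dim\Lambda\geq2.$$
On $\Lambda$ we may write $\Pf(\theta)=Q(\theta)n$, $\Pf(\theta^\sharp)=Q^\sharp(\theta)m$ and $\theta\wedge\eta=\lambda(\theta)n$, with $Q,Q^\sharp$ quadratic and $\lambda$ linear. The fibre in $\mathcal Y$ is then the scheme
\begin{equation}\label{eqn:fibre}
\{\theta\in\Lambda:\ \lambda(\theta)=1,\ \ Q(\theta)+Q^\sharp(\theta)=0,\ \ Q(\theta)\neq0\},
\end{equation}
with $x=-Q(\theta)$.

For general $(n,m)\in E^*\times E^*$ there is $\theta_1$ with $\Phi(\theta_1)=(-n,m)$. For a general decomposable $\eta\in\bigwedge^2\ker n$ we have $\lambda(\theta_1)\neq0$, and then $\theta_1/\lambda(\theta_1)$ lies in \eqref{eqn:fibre}. The variety of such triples $(\eta,n,m)$ is irreducible. Hence $\pi_\xi$ is dominant for general $\xi$. Its general fibre \eqref{eqn:fibre} is thus finite and non-empty, which forces $\dim\Lambda=2$.

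Now choose a non-zero diagonal matrix $\tau$ which maps the plane $a$ into $\ker n$ and the plane $b$ into $\ker m$; these are four linear conditions on five entries. At least two entries of $\tau$ are non-zero, since no coordinate of a general $m$ vanishes. So $\theta_0=(\tau_i\tau_ja_{ij})$ is a non-zero element of $\Lambda$. Both $\theta_0$ and $\theta_0^\sharp=(\tau_i\tau_jb_{ij})$ are decomposable, so the binary forms $Q$ and $Q^\sharp$ have a common linear factor. This factor is invertible on \eqref{eqn:fibre}, which is therefore open in an affine linear space. Being finite, it is a single reduced point.
\end{proof}

\begin{corollary}\label{cor:rational}
Let $F\supset k$ be a field, and let $\mathcal U\to S_F$ be a twist of $\cT_F$ by an element of $\HH^1(F,T)$. If $\mathcal U$ has an $F$-point lying over the generic point of $S$, then $\mathcal U$ is $F$-rational.
\end{corollary}
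\begin{proof}
The span of the equations of the lines is Galois stable, so the projection from the given point is defined over $F$. The set of $\xi$ for which $\pi_\xi$ is birational is constructible and $T$-invariant. By Proposition \ref{prop:tangent}, it contains the preimage of a dense open subset of $S$.
\end{proof}

\subsection{Zero-cycles}
The next lemma is a case of a theorem of Colliot-Th\'el\`ene and Coray \cite{CTC79}. To cover all fields, we prove it by the specialisation method of \cite{CT20}.

\begin{lemma}\label{lem:effective}
Let $X$ be a smooth cubic surface containing a line, over any field $F$. Every zero-cycle of degree $1$ on $X$ is rationally equivalent to a rational point.
\end{lemma}
\begin{proof}
Let $O\in X(F)$ and let $f$ be the class of the conics residual to the line. Let $Z$ be an effective zero-cycle of degree $n\geq1$, and put $g=\lceil(n+1)/3\rceil$. We claim that, modulo multiples of $O$, each of $Z$ and $-Z$ is equivalent to an effective cycle of degree $g$. Since $g<n$ for $n\geq2$, the lemma follows from this by induction.

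The system $|-K_X+(g-1)f|$ is very ample, of dimension $3g\geq n+1$, and its smooth members have genus $g$. Consider the pairs $(Z_1,O_1)\in\Hilb^n(X)\times X$ which consist of $n+1$ distinct points imposing independent conditions on the system and lying on a smooth member. They form a non-empty open subset. Lift $Z$ to a subscheme. As $\Hilb^n(X)\times X$ is smooth and irreducible, $(Z,O)$ is the specialisation of an $F((\tau))$-point $(Z_1,O_1)$ of this open subset. There is a smooth member through $Z_1$ and $O_1$ defined over $F((\tau))$, and Riemann--Roch on this curve proves the claim for $(Z_1,O_1)$. Specialisation preserves effectivity and rational equivalence, so the claim follows.
\end{proof}

\begin{lemma}\label{lem:point}
Let $F\supset k$ be an infinite field and $\gamma\in\alpha(\CH_0(S_F))$. There is a point $Q\in S(F(\PP^2))$, lying over the generic point of $S$, with $\alpha(Q)=\gamma$.
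\end{lemma}
\begin{proof}
There is a dominant map $\psi:\PP^2\dashrightarrow S$ over $k$ \cite{Kne15}. By \eqref{eqn:type}, the torsor $\psi^*\cT$ is induced from a $\mathbb G_m$-torsor. So $\alpha(\psi(y))=0$ for every field-valued point $y$ at which $\psi$ is defined. Choose such a point $O=\psi(y)\in S(F)$ on none of the lines, and let $X$ be the cubic surface obtained by blowing it up. We identify $\CH_0(X)$ with $\CH_0(S_F)$. The section of $X$ by a line has class $K_S^2-O$. This is killed by $\alpha$, since $K_S^2$ is defined over $k$.

By Lemma \ref{lem:effective} there is $Q_0\in X(F)$ with $\alpha(Q_0)=-\gamma$. Let $Q_1\in X(F(\PP^2))$ be the image under $\psi$ of the generic point, and let $Q$ be the third point of $X$ on the line through $Q_0$ and $Q_1$. Then $\alpha(Q)=\gamma$. Moreover $Q$ is the image of $Q_1$ under a birational involution of $X$, so it lies over the generic point.
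\end{proof}

\subsection{Proof of Theorem \ref{thm:dp4}}
The implication $(1)\Rightarrow(2)$ is \cite[Prop.~2.A.1]{CTS87}, and $(2)\Rightarrow(3)$ holds because permutation lattices have trivial $\HH^1$.

\subsubsection*{$(2)\Rightarrow(1)$}
Write $M=P\oplus Q\cong P'\oplus Q'$ with $Q,Q'$ permutation lattices, and let $T_M$ be the torus with character lattice $M$. The projections $M\to P$ and $M\to P'$ are the types of $T_M$-torsors over $S$ and $S'$. Let $\mathcal V\to S\times S'$ be the difference of their pull-backs.

Put $F=k(S')$. The generic fibre of $\mathcal V\to S'$ is the product of a quasi-trivial torus and the twist $\mathcal U$ of $\cT_F$ by a class $\gamma\in\HH^1(F,T)$. Here $\gamma$ is the generic fibre of the $T$-torsor over $S'$ whose type is the composite $P\to M\to P'$. As $P$ is unimodular, Theorem \ref{thm:Tate} shows that this map is induced by a $2$-cycle on $S\times S'$. By Lemmas \ref{lem:generic} and \ref{lem:point}, the variety $\mathcal U$ has an $F(\PP^2)$-point over the generic point of $S$. It is therefore rational over $F(\PP^2)$, by Corollary \ref{cor:rational}. Thus $\mathcal V$ is stably birational to $S'$. By symmetry it is also stably birational to $S$.

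\subsubsection*{$(3)\Rightarrow(2)$}
If $S$ is not minimal then it is rational, so $P$ is similar to $0$ and $\nu(S)=\infty$. If $S$ is minimal, then the action of $\sigma$ on $P\oplus\ZZ$ is one of Nos.~6--11 of \cite[Tab.~7.1]{BFL19}; see also \cite{Man86}. The classes of the powers of $\sigma$ can be read off from their eigenvalues, and that table gives the following.
$$\begin{array}{c|c|c|c|c}
\text{No.}&\text{Manin's type}&\text{Order}&\HH^1(k_n,P)\neq0\text{ for}&\nu\\
\hline
11&\text{IV}&2&n\equiv1\bmod2&1\\
9&\text{X}&4&n\equiv1\bmod2&1\\
10&\text{V}&4&n\equiv2\bmod4&2\\
8&\text{II}&6&n\equiv3\bmod6&3\\
6&\text{I}&12&n\equiv3\bmod6&3\\
7&\text{XVIII}&8&n\equiv4\bmod8&4
\end{array}$$
Each non-zero group here is $(\ZZ/2\ZZ)^2$. It remains to compare No.~11 with No.~9, and No.~8 with No.~6.

For Nos.~11 and 9, let $G=\langle\sigma\rangle$ have order $4$. Since $\HH^1(\langle\sigma^2\rangle,P)=0$, the group $\HH^1(G,P)$ is inflated from $G/\langle\sigma^2\rangle$. It therefore has a basis of cocycles $\sigma\mapsto p_i$ with $\sigma p_i=-p_i$, for $i=1,2$. Let $\ZZ^-$ denote $\ZZ$ with $\sigma$ acting as $-1$. The $p_i$ define a map $(\ZZ^-)^2\to P$ satisfying the hypothesis of Lemma \ref{lem:similar}. So in both cases $P$ is similar to $(\ZZ^-)^2$.

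Finally let $P,P'$ be of classes Nos.~8 and 6, and let $G$ have order $12$. Write $P_{(2)}=P_0\oplus P_1$, where $P_0$ is the part fixed by $\sigma^4$ and $P_1$ is its complement, and similarly for $P'$. For every subgroup $U$ we have
$$\HH^1(U,P_0)=\HH^1(U\langle\sigma^4\rangle,P_{(2)})=0$$
by the table, and likewise for $P_0'$. The eigenvalues show that $P_1$ and $P_1'$ are both free of rank one over $\ZZ_{(2)}[\sigma]/(\sigma^2-\sigma+1)$. An odd multiple of the composite $P_{(2)}\to P_1\cong P_1'\to P'_{(2)}$ therefore gives a map $P\to P'$ to which Lemma \ref{lem:similar} applies.

\smallskip
\noindent Theorem \ref{thm:dp4} is now proved. Corollary \ref{cor:dp4} follows, since the zeta function determines the class of $\sigma$ in $W(\mathbf E_6)$, and hence the lattice $P\oplus\ZZ$. \qed

\begin{thebibliography}{CTSSD87}

\bibitem[BFL19]{BFL19}
B. Banwait, F. Fit\'e and D. Loughran, Del Pezzo surfaces over finite fields and their Frobenius traces. \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{167} (2019).

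\bibitem[BCTSS85]{BCTSS85}
A. Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, Vari\'et\'es stablement rationnelles non rationnelles. \emph{Ann. of Math.} \textbf{121} (1985).

\bibitem[CT19]{CT19}
J.-L. Colliot-Th\'el\`ene, Surfaces stablement rationnelles sur un corps quasi-fini. \emph{Izv. Math.} \textbf{83} (2019).

\bibitem[CT20]{CT20}
J.-L. Colliot-Th\'el\`ene, Z\'ero-cycles sur les surfaces de del Pezzo (Variations sur un th\`eme de Daniel Coray). \emph{Enseign. Math.} \textbf{66} (2020).

\bibitem[CTC79]{CTC79}
J.-L. Colliot-Th\'el\`ene and D. Coray, L'\'equivalence rationnelle sur les points ferm\'es des surfaces rationnelles fibr\'ees en coniques. \emph{Compositio Math.} \textbf{39} (1979).

\bibitem[CTK13]{CTK13}
J.-L. Colliot-Th\'el\`ene and B. Kahn, Cycles de codimension $2$ et $H^3$ non ramifi\'e pour les vari\'et\'es sur les corps finis. \emph{J. K-Theory} \textbf{11} (2013).

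\bibitem[CTS87]{CTS87}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, La descente sur les vari\'et\'es rationnelles, II. \emph{Duke Math. J.} \textbf{54} (1987).

\bibitem[CTSSD87]{CTSSD87}
J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, Intersections of two quadrics and Ch\^atelet surfaces, I and II. \emph{J. reine angew. Math.} \textbf{373} and \textbf{374} (1987).

\bibitem[EM75]{EM75}
S. Endo and T. Miyata, On a classification of the function fields of algebraic tori. \emph{Nagoya Math. J.} \textbf{56} (1975).

\bibitem[Gil14]{Gil14}
S. Gille, On Chow motives of surfaces. \emph{J. reine angew. Math.} \textbf{686} (2014).

\bibitem[Isk96]{Isk96}
V. A. Iskovskikh, Factorization of birational maps of rational surfaces from the viewpoint of Mori theory. \emph{Russian Math. Surveys} \textbf{51} (1996).

\bibitem[Kne15]{Kne15}
A. Knecht, Degree of unirationality for del Pezzo surfaces over finite fields. \emph{J. Th\'eor. Nombres Bordeaux} \textbf{27} (2015).

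\bibitem[KST89]{KST89}
B. Kunyavski\u{\i}, A. Skorobogatov and M. Tsfasman, Del Pezzo surfaces of degree four. \emph{M\'em. Soc. Math. France} \textbf{37} (1989).

\bibitem[Lic69]{Lic69}
S. Lichtenbaum, Duality theorems for curves over $p$-adic fields. \emph{Invent. Math.} \textbf{7} (1969).

\bibitem[Man86]{Man86}
Yu. I. Manin, \emph{Cubic forms}. Second edition, North-Holland, 1986.

\bibitem[MB89]{MB89}
L. Moret-Bailly, Groupes de Picard et probl\`emes de Skolem, II. \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{22} (1989).

\bibitem[Pir11]{Pir11}
A. Pirutka, Sur le groupe de Chow de codimension deux des vari\'et\'es sur les corps finis. \emph{Algebra Number Theory} \textbf{5} (2011).

\bibitem[Sal88]{Sal88}
P. Salberger, Zero-cycles on rational surfaces over number fields. \emph{Invent. Math.} \textbf{91} (1988).

\bibitem[Sko01]{Sko01}
A. Skorobogatov, \emph{Torsors and rational points}. Cambridge University Press, 2001.

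\bibitem[Swa10]{Swa10}
R. G. Swan, The flabby class group of a finite cyclic group. In \emph{Fourth International Congress of Chinese Mathematicians}, Amer. Math. Soc., 2010.

\bibitem[Tat66]{Tat66}
J. Tate, Endomorphisms of abelian varieties over finite fields. \emph{Invent. Math.} \textbf{2} (1966).

\bibitem[Tia25]{Tia25}
Z. Tian, Local-global principle and integral Tate conjecture for certain varieties. \emph{J. Amer. Math. Soc.} \textbf{38} (2025).

\bibitem[TZ26]{TZ26}
Yu. Tschinkel and Z. Zhang, Universal torsors over quartic del Pezzo surfaces and stable rationality. Preprint, 2026.

\end{thebibliography}

\end{document}
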